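\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb C}
\newcommand\CP{\mathbb{CP}}
\newcommand\bP{\mathbb P}
\newcommand\bE{\mathbb E}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cU{\mathcal U}
\newcommand\ep{\varepsilon}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Fol{Fol}
\DeclareMathOperator\Real{Re}

\title[Foliations of high degree have dense leaves]{Most holomorphic foliations of high degree\\ are minimal and ergodic}
\author{Claude}
\date{Autonomous unpublished manuscript}

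\begin{document}

\begin{abstract}
We prove that a random holomorphic foliation by curves of degree~$d$ on $\CP^n$ has all its leaves dense and is ergodic, except on an event whose probability decays faster than any power of~$d$. This answers, in the limit of high degree, the classical question of whether the leaves of a typical algebraic differential equation are dense. In particular, most foliations have no exceptional minimal set. The proof starts from the method by which Enciso, Peralta-Salas and Romaniega found chaos in random Beltrami fields: one builds a single stable example and lets the Gaussian measure reproduce it. To control every leaf, we show that one suitably shaped copy of the example captures all the leaves of the manifold. The result holds on any projective manifold of dimension at least two.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial differential equation on $\CC^n$, with complex time, defines a singular foliation of $\CP^n$ by Riemann surfaces. The foliation is called {\em minimal} if all its leaves are dense, and {\em ergodic} if every measurable union of leaves has zero or full Lebesgue measure. Singular points are not counted as leaves.

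Hudai-Verenov~\cite{HV} and Ilyashenko~\cite{Il78} discovered that the leaves of a typical polynomial vector field on $\CC^2$ are dense in $\CC^2$; see also~\cite{IY}. Their arguments use the holonomy of the line at infinity, which is invariant for these fields. Among the foliations of $\CP^2$ of a given degree $d\geq2$, however, those with an invariant line are exceptional: by Jouanolou's theorem~\cite{Jo}, almost every foliation has no algebraic leaf at all. Whether the leaves of a typical foliation are nevertheless dense is a long-standing problem; see~\cite{Il08,LR}. A weaker question comes from the work of Camacho, Lins Neto and Sad~\cite{CLS}. They asked if a foliation of $\CP^2$ can have an {\em exceptional minimal set}, which amounts to having a leaf whose closure contains no singular point.

The strongest positive result is due to Loray and Rebelo~\cite{LR}, following earlier work of Mjuller~\cite{Mj}. For all $n,d\geq2$ they obtained a nonempty open set of minimal and ergodic foliations, by perturbing special examples. In the other direction, Alvarez and Deroin~\cite{AD} proved that Jouanolou's foliation of degree~2 is structurally stable and has no dense leaf. Thus minimality does not hold almost everywhere in every degree, and one has to ask how large a part of the parameter space it occupies. The perturbative constructions give no estimate of this. To the best of our knowledge, it was not known whether the proportion of minimal foliations stays bounded away from zero as $d\to\infty$, nor whether the proportion without exceptional minimal sets does.

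We shall prove that both proportions tend to~1.

\subsection{Overview of the probabilistic method}

Enciso, Peralta-Salas and Romaniega~\cite{EPR} faced a similar gap in fluid mechanics. Beltrami fields with complicated dynamics could be constructed, but nothing was known about how common they are. Building on the Nazarov--Sodin theory of nodal sets~\cite{NS09,NS16}, they proved that a Gaussian random Beltrami field has a positive density of horseshoes and knotted invariant tori. Their argument has three steps. First, one perturbs an integrable field to get a single example in which the desired dynamics is stable. Second, the Gaussian measure gives positive probability to every neighborhood of the example. Third, a large region offers so many opportunities that the example does appear.

Related barrier arguments were used by Gayet and Welschinger~\cite{GW} for real algebraic hypersurfaces, and by Lundberg~\cite{Lu} for limit cycles of real planar fields. In all these works the conclusion is that some part of the space contains the desired object. Minimality is a statement about every leaf, so it needs a further ingredient.

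\subsection{Random foliations on $\CP^n$}

The foliations by curves of degree~$d$ are parametrized by the projective space $\Fol(n,d)$ of lines in $H^0(\CP^n,T\CP^n\otimes\mathcal O(d-1))$. The unitarily invariant $L^2$ product on sections determines a Fubini--Study volume on $\Fol(n,d)$, which we normalize to have total mass~1.

\begin{theorem}\label{T.P}
For every $n\geq2$ and $K>0$ there is a constant $C$ with the following property. For each $d\geq1$ there is an open subset of $\Fol(n,d)$, of volume at least $1-Cd^{-K}$, which consists of minimal and ergodic foliations.
\end{theorem}

Every foliation of $\CP^n$ has a singular point, and a dense leaf accumulates on it. Hence:

\begin{corollary}
For every $K>0$, the foliations of degree~$d$ of $\CP^2$ that have an exceptional minimal set lie in a set of volume $O(d^{-K})$.
\end{corollary}

\begin{remark}
These statements are asymptotic. We do not decide whether some foliation has an exceptional minimal set, nor whether minimality holds almost everywhere in a fixed large degree.
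\end{remark}

\subsection{Random foliations on projective manifolds}

The proof does not use the symmetries of $\CP^n$. Let $X$ be a compact connected complex manifold of dimension $n\geq2$, and let $L$ be a holomorphic Hermitian line bundle on~$X$ with positive curvature. The curvature defines a K\"ahler metric, and hence an $L^2$ norm on
\[
\cH_d:=H^0(X,TX\otimes L^d)\,.
\]
A {\em Gaussian random foliation} is the foliation defined by a random section $V\in\cH_d$ with density proportional to $e^{-\|V\|^2}$.

\begin{theorem}\label{T.X}
For every $K>0$ there is a constant $C=C(X,L,K)$ such that, for all large~$d$, there is an open set $\cU_d\subset\cH_d$ with
\[
\bP(V\in\cU_d)\geq1-Cd^{-K}
\]
whose elements have finitely many zeros and define minimal and ergodic foliations.
\end{theorem}

The Gaussian measure projects to the Fubini--Study volume, so Theorem~\ref{T.P} is the case $X=\CP^n$, $L=\mathcal O(1)$. For general~$X$, Coutinho and Pereira~\cite{CP} proved that the leaves of a very general foliation of high degree are Zariski dense. Theorem~\ref{T.X} gives density in the usual topology.

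\subsection{Some remarks on the proof}

Let $Y$ be the closure of the set of regular points near which the foliation fails to be minimal and ergodic. The method of~\cite{EPR} produces many small balls that miss~$Y$. This is not enough, since a union of complex curves can avoid a large collection of small balls.

The additional observation is the following. Measure lengths in units of $d^{-1/2}$, and suppose that $Y$ touches a ball of large radius~$\rho$ from outside. The maximum principle then produces a piece of leaf that is within $O(1/\rho)$ of a complex hyperplane. We show that this has probability $O(\rho^{-K})$ for every~$K$. The bound is summable over all possible contact points, so a large ball that misses $Y$ can be inflated until it fills~$X$.

The difficulty is to obtain the first ball. Forcing the section to resemble an arbitrary model on a ball of radius~$R$ requires a deterministic term that is exponentially large in~$R$, and this destroys the estimate for flat leaves. We avoid this by building the model from theta functions, which grow at exactly the same rate as the Gaussian field. An amplitude $\log R$ is then enough. We only need to understand the leaves of the model that cross one hyperplane.

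\subsection{Outline of the paper}

Section~\ref{S.Gauss} collects the facts we need about Gaussian sections. Section~\ref{S.good} gives a stable local criterion for minimality and ergodicity, and Section~\ref{S.model} constructs the model. The estimate for flat leaves is proved in Section~\ref{S.exposed}. These results are combined in Section~\ref{S.proof}.

\section{Gaussian random foliations}\label{S.Gauss}

From now on we multiply the K\"ahler metric by~$d$. Distances, balls $B(z,r)\subset X$, volumes and norms refer to this rescaled metric. This multiplies the $L^2$ norm by a constant, which does not affect the law of the foliation. Euclidean balls centered at the origin are denoted by~$B_r$. The degree $d$ is always large, and the positive constants $c,C$ do not depend on~$d$ or on the point of~$X$ under consideration.

For each $z\in X$ choose holomorphic coordinates $w$ centered at~$z$ and a holomorphic frame $e$ of~$L$ such that
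\[
|e|^2=e^{-\varphi}\,,\qquad \varphi(w)=|w|^2+O(|w|^3)\,,\qquad\varphi(w)\geq\tfrac12|w|^2\,.
\]
We take them on a ball of fixed radius in~$w$, with bounds uniform in~$z$. The {\em chart at~$z$} is the coordinate $\xi:=\sqrt d\,w$. In this chart a section reads $V=V_z\otimes e^d$, where $V_z(\xi)$ is a holomorphic vector field defining the same foliation as~$V$. For fixed~$r$, the following hold on $B_r$ as $d\to\infty$, uniformly in~$z$:
\begin{itemize}
\item the metric is Euclidean up to an error $O(d^{-1/2})$ in $C^2$;
\item $|V|=(1+o(1))\,|V_z(\xi)|\,e^{-|\xi|^2/2}$;
\item the transition to the chart at any point of $B(z,r)$ differs by $o(1)$ from an affine unitary map.
\end{itemize}
The mean value inequality therefore gives
\begin{equation}\label{mean}
|V(z)|^2\leq C\int_{B(z,1)}|V|^2\qquad\text{for all }V\in\cH_d\,.
\end{equation}

We use two general properties of the Gaussian measure. The first is concentration~\cite{Le}: if $F:\cH_d\to\mathbb R$ is $\lambda$-Lipschitz, then
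\begin{equation}\label{conc}
\bP(|F-\bE F|\geq t)\leq2e^{-t^2/\lambda^2}\,.
\end{equation}
The second is that, for any $S\in\cH_d$ and any Borel set $E\subset\cH_d$,
\begin{equation}\label{shift}
\bP(V\in E)\geq e^{-2\|S\|^2}\,\bP(V+S\in E)^2\,.
\end{equation}
This follows from the Cauchy--Schwarz inequality, because the law of $V+S$ has density $e^{2\Real\langle V,S\rangle-\|S\|^2}$ with respect to the law of~$V$.

By~\eqref{mean}, evaluation at a point is a uniformly bounded operator of rank at most~$n$, so $\bE|V(z)|^2\leq C$. Using~\eqref{mean} again, the function $\sup_{B(z,5)}|V|$ is $C$-Lipschitz and has bounded mean. Hence
\begin{equation}\label{tail}
\bP\Big(\sup_{B(z,5)}|V|>t\Big)\leq Ce^{-ct^2}\,.
\end{equation}

The role of the global approximation theorem in~\cite{EPR} is played here by the standard peak sections; compare~\cite{Ti,GW}.

\begin{lemma}\label{L.peak}
For each polynomial map $P:\CC^n\to\CC^n$ and each $z\in X$ there is a section $S\in\cH_d$, linear in~$P$, such that the following hold as $d\to\infty$, uniformly in~$z$:
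\begin{enumerate}
\item $S_z\to P$ uniformly on compact sets;
\item $\|S\|$ stays bounded;
\item $\sup_X|S|\leq C\sup_{\CC^n}\big(|P|e^{-|\xi|^2/2}\big)+o(1)$, with $C$ independent of~$P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi(w)$ be a fixed cutoff function equal to~1 near $w=0$, and put $S':=\chi\,P(\xi)\otimes e^d$. Then $|S'|\leq C|P|e^{-|\xi|^2/4}$, and $|S'|\to|P|e^{-|\xi|^2/2}$ on compact sets. Thus $S'$ satisfies (1)--(3), and $\|\bar\partial S'\|=O(e^{-cd})$. For large~$d$, the curvature of $TX\otimes L^d\otimes K_X^{-1}$ is bounded below in the sense of Nakano by a fixed positive multiple of the rescaled metric. By H\"ormander's $L^2$ estimate~\cite[Chapter~VIII]{De}, the orthogonal projection $S$ of $S'$ onto $\cH_d$ satisfies $\|S-S'\|\leq C\|\bar\partial S'\|$. This gives~(2). Items (1) and~(3) then follow from the mean value inequality.
\end{proof}

\begin{corollary}\label{C.cov}
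Fix positive integers $N,J$. There is $c>0$ such that, for large~$d$ and all $z\in X$, each of the following Gaussian vectors has covariance matrix at least $cI$:
\begin{enumerate}
\item the derivatives of $V_z$ of orders $0,\dots,N$ at a point of $B_2$;
\item the values of $V_z$ at $J$ points of $B_2$ at mutual distances at least $1/(4J)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The vector has the form $EV$ for a linear map~$E$, and its covariance is $EE^*$. It is therefore enough to find a uniformly bounded right inverse of~$E$. The corresponding interpolation problem is solved, with uniform bounds, by polynomials of degree at most $\max\{N,J\}$. Lemma~\ref{L.peak} turns this solution into a uniformly bounded map $E'$ with $EE'=I+o(1)$.
\end{proof}

In particular, $TX\otimes L^d$ is generated by its sections. By Sard's theorem, the open set $\cH_d^*$ of sections whose zeros are all nondegenerate has probability~1. These sections have finitely many zeros.

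\section{Preliminaries about holonomy and dense leaves}\label{S.good}

A regular point of a foliation is {\em good} if it has a neighborhood $W$, made of regular points, such that:
\begin{itemize}
\item every leaf that meets $W$ is dense in~$W$;
\item every measurable union of leaves has zero or full measure in~$W$.
\end{itemize}
Both properties pass to open subsets of~$W$. They are also preserved by local flows along the leaves. So the good points form an open set which is a union of leaves. A point that is good for the restriction of a foliation to an open set is good for the whole foliation.

If $V\in\cH_d^*$ and all its regular points are good, then the foliation is minimal and ergodic. Indeed, the regular set is connected, and the closure of a leaf in it is both open and closed. Likewise, whether a measurable union of leaves has zero or full measure near a point is a locally constant property.

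The next lemma provides good points. Covering a ball by its images under contractions is a classical source of dense orbits. The idea of also correcting the derivative at each step, so as to get ergodicity in higher dimension, appears in the work of Fakhari, Nassiri and Rajabzadeh~\cite{FNR}. Put $m:=n-1$, and let $\cA$ be the compact set of affine maps $u\mapsto Mu+t$ of $\CC^m$ with $|t|\leq1$ and $\|4M-I\|\leq\frac15$.

\begin{lemma}\label{L.cover}
There is $\eta_0>0$ with the following property. Let $\sim$ be an equivalence relation on $B_3\subset\CC^m$. Assume that for each $A\in\cA$ there is a holomorphic map $\gamma:B_3\to B_3$ with $\sup_{B_3}|\gamma-A|<\eta_0$ and $\gamma(u)\sim u$ for all~$u$. Then every class that meets $B_1$ is dense in~$B_1$, and every measurable union of classes has zero or full measure in~$B_1$.
\end{lemma}

\begin{proof}
If $\eta_0$ is small, each of these maps sends $B_2$ into itself and satisfies $\|D\gamma\|\leq\frac13$ and $\|D^2\gamma\|\leq C\eta_0$ on~$B_2$. Fix $u_0\in B_1$. We choose inductively maps $\gamma_k$ and points $u_k\in B_1$ with $\gamma_k(u_k)=u_{k-1}$. Write
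\[
\Phi_k:=\gamma_1\circ\dots\circ\gamma_k\,,\qquad\Psi_k:=4^k(\Phi_k-u_0)\,,\qquad N_k:=D\Psi_k(u_k)\,,
\]
so that $N_0=I$ and $\Psi_k=4\Psi_{k-1}\circ\gamma_k$.

Suppose that $\|N_{k-1}-I\|\leq\frac1{10}$. Then the map $u\mapsto\frac14N_{k-1}^{-1}u+u_{k-1}$ belongs to~$\cA$; let $\gamma_k$ approximate it. The equation $\gamma_k(u_k)=u_{k-1}$ has a solution with $|u_k|\leq C\eta_0$, and
\[
N_k=4N_{k-1}D\gamma_k(u_k)=I+O(\eta_0)\,.
\]
The constant does not depend on~$k$, so the induction continues.

Let $b_k:=\sup_{B_2}\|D^2\Psi_k\|$. Then $b_0=0$, and the chain rule gives $b_k\leq\frac49b_{k-1}+C\eta_0(1+b_{k-1})$. Hence $b_k=O(\eta_0)$, and $\|D\Psi_k-I\|\leq\frac12$ on $B_2$ for all~$k$. Thus $\Phi_k$ maps $B_1$ injectively into the ball of radius $3\cdot4^{-k}$ about~$u_0$, with real Jacobian at least $c\,4^{-2mk}$.

For any $u\in B_1$ we have $u\sim\Phi_k(u)\to u_0$, which proves density. If a union of classes $E$ has positive measure in~$B_1$, it contains the sets $\Phi_k(E\cap B_1)$, so it has positive upper density at~$u_0$. Since $u_0$ is arbitrary, the complement of $E$ has no density point in~$B_1$.
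\end{proof}

Let $v$ be a holomorphic vector field on an open set $U\subset\CC^n$. A point is {\em stably good} for~$v$ if there are a neighborhood $W$ of the point, an open set $U'$ with $W\subset U'\Subset U$, and $\eta>0$, such that all points of $W$ are good for every holomorphic field $v'$ on $U'$ with $\sup_{U'}|v'-v|<\eta$. Local flows depend continuously on the field, so the stably good points form an open union of leaves. This set does not change if $v$ is multiplied by a nonvanishing holomorphic function.

\begin{corollary}\label{C.stable}
Consider a transversal to~$v$ parametrized by $B_4\subset\CC^m$. Assume that each $A\in\cA$ is within $\eta_0/2$, uniformly on $B_4$, of a holonomy map of this transversal. Then the center of the transversal is stably good.
\end{corollary}

\begin{proof}
Since $\cA$ is compact, finitely many holonomy maps approximate all its elements within $2\eta_0/3$. For $v'$ close to~$v$, these maps persist on $B_3$ and change by less than $\eta_0/3$. Apply Lemma~\ref{L.cover} to the relation of lying on the same leaf of~$v'$. All the points of a flow box over $B_1$ are then good, and this flow box contains a neighborhood of the center that does not depend on~$v'$.
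\end{proof}

\section{A periodic foliation that is stably minimal along a hyperplane}\label{S.model}

We write $\xi=(x,y)\in\CC^m\times\CC$. The purpose of this section is to prove the following result. What matters is that the weight $e^{|x|^2/2}$ is the same in the growth bound and in the allowed error.

\begin{proposition}\label{P.model}
There are an entire vector field $\Theta$ on $\CC^n$ and constants $a,\eta\in(0,1)$ and $b,D\geq1$ such that:
\begin{enumerate}
\item $|\Theta(x,y)|\leq C(1+|y|)^De^{|x|^2/2}$.
\item Let $x^0\in\CC^m$, and let $v$ be a holomorphic field on $\{|x-x^0|<b,\ |y|<b\}$ with $|v-\Theta|\leq\eta\,e^{|x|^2/2}$. Then the points $(x^0,y)$ with $|y|\leq a$ are good for~$v$.
\end{enumerate}
\end{proposition}

We start from a field that does not depend on~$y$. Let $\Lambda:=\sqrt{2\pi}\,(\mathbb Z+i\mathbb Z)$. The entire functions of one variable satisfying
\[
\sigma(t+\omega)=e^{t\bar\omega+|\omega|^2/2}\sigma(t)\qquad(\omega\in\Lambda)
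\]
are the sections of a line bundle of degree~2 on $\CC/\Lambda$. They have a basis $\sigma_0,\tau$ without common zeros, and $g:=\tau/\sigma_0$ is a nonconstant elliptic function. Let $\Sigma\subset\CC$ be the discrete set of poles and critical points of~$g$, and put $\Omega:=(\CC\setminus\Sigma)^m$.

Choose distinct regular values $c_1,\dots,c_m\in\CC$ of~$g$ and set $\sigma_k:=\tau-c_k\sigma_0$. The zero sets $Z_k=g^{-1}(c_k)$ of $\sigma_1,\dots,\sigma_m$ are disjoint from each other and from~$\Sigma$. Define
\[
\theta_k(x):=\prod_{j=1}^m\sigma_k(x_j)\quad(0\leq k\leq m)\,,\qquad\Theta^0:=(\theta_1,\dots,\theta_m,\theta_0)\,.
\]
Since $\theta_0\neq0$ on~$\Omega$, the field $\Theta^0$ is transverse to the fibers $\{y=\text{const}\}$ on $\Omega\times\CC$.

\begin{lemma}\label{L.escape}
Every local integral curve $(x(t),y(t))$ of $\Theta^0$ satisfies $x(t)\in\Omega$ for all small $t\neq0$. In particular, $\Theta^0$ has no zeros and $y$ is not constant on any leaf.
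\end{lemma}

\begin{proof}
Let $I$ be the set of indices $k$ such that $x_k(t)$ is constant. If the claim fails, the identity theorem gives an index $k_0\in I$ with $x_{k_0}\in\Sigma$. For each $k\in I$ we have $\theta_k(x(t))\equiv0$, so one factor of $\theta_k$ vanishes identically. Hence there is $\pi(k)\in I$ with $x_{\pi(k)}\in Z_k$. The map $\pi:I\to I$ is injective because the sets $Z_k$ are disjoint. It omits $k_0$ because these sets miss~$\Sigma$. This is impossible, as $I$ is finite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P.model}]
Let $\Pi\subset\CC^m$ be a compact fundamental domain of~$\Lambda^m$. By Lemma~\ref{L.escape}, the leaf of $\Theta^0$ through any point $(x^0,0)$ crosses some fiber $\{y=y'\}$, with $y'\neq0$, transversally at a point of $\Omega\times\{y'\}$. Nearby leaves cross the same fiber nearby. By compactness there are distinct nonzero numbers $y_1,\dots,y_{l_0}$ and a compact set $Q\subset\Omega$ such that every leaf through $\Pi\times\{0\}$ meets some $Q\times\{y_l\}$. Fix a compact neighborhood $Q'\subset\Omega$ of~$Q$.

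Let $e_1,\dots,e_m$ be the standard basis of $\CC^m$, and let $F_1,\dots,F_{j_0}$ be a list of the vector fields
\[
e_k\,,\qquad ie_k\,,\qquad g(x_{k'})\,e_k\,,\qquad ig(x_{k'})\,e_k\qquad(1\leq k,k'\leq m)\,.
\]
Put $f:=(\theta_1,\dots,\theta_m)/\theta_0$. For small $\mu>0$ we insert a cluster of poles next to each~$y_l$:
\begin{equation}\label{ode}
\frac{dx}{dy}=G^\mu(x,y):=f(x)+\frac\mu{2\pi i}\sum_{l=1}^{l_0}\sum_{j=1}^{j_0}\frac{F_j(x)}{y-y_l+j\mu^2}\,.
\end{equation}
Each $\theta_0F_j$ is entire. So the field $\Theta^\mu:=\theta_0(x)\,(G^\mu,1)$ is holomorphic away from the fibers $\{y=y_l-j\mu^2\}$. As $\mu\to0$ it tends to $\Theta^0$, uniformly on compact sets that miss the fibers $\{y=y_l\}$.

\smallskip\noindent{\em Step 1: for small $\mu$, every leaf of $\Theta^\mu$ through $\Pi\times\{0\}$ meets some $Q'\times\{y_l\}$.}
Fix a small $\delta>0$. The leaf of $\Theta^0$ through a point $(x^0,0)\in\Pi\times\{0\}$ crosses a fiber $\{y=y_l+\delta\}$ at a point whose $x$-coordinate is within $C\delta$ of~$Q$. The fibers over $y_1,\dots,y_{l_0}$ meet this leaf in a discrete subset, so the two points can be joined by a path in the leaf that avoids them. By continuous dependence, and by the compactness of~$\Pi$, the same crossing occurs for $\Theta^\mu$, for all $x^0\in\Pi$ and all small~$\mu$.

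Now integrate~\eqref{ode} along the segment from $y_l+\delta$ to~$y_l$. As long as $x\in Q'$ we have
\[
|G^\mu|\leq C+\frac{C\mu}{|y-y_l|+\mu^2}\,.
\]
Thus $x$ moves by at most $C\delta+C\mu\log(1/\mu)$. It stays in $Q'$ if first $\delta$ and then $\mu$ are chosen small.

\smallskip\noindent{\em Step 2: for small $\mu$, every point of $Q'\times\{y_l\}$ is stably good for~$\Theta^\mu$.}
In the variable $\zeta:=(y-y_l)/\mu^2$, Equation~\eqref{ode} reads
\[
\frac{dx}{d\zeta}=\frac\mu{2\pi i}\sum_j\frac{F_j(x)}{\zeta+j}+O(\mu^2)\,.
\]
Take a fixed loop based at $\zeta=0$ that winds once around $-j$ and does not wind around the other poles. Its holonomy is
\[
\gamma_j(x)=x+\mu F_j(x)+O(\mu^2)\,,
\]
uniformly on compact subsets of~$\Omega$. By the convergence of Euler's method, $\gamma_j^{\lfloor t/\mu\rfloor}$ tends to the flow of $F_j$ at the real time~$t$ as $\mu\to0$. By the Lie--Trotter formula, the time-one map of any real linear combination of the $F_j$ is then approximated by holonomy maps as $\mu\to0$. The approximation is uniform for bounded coefficients and for trajectories that stay in a compact subset of~$\Omega$.

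Let $x'\in Q'$, and let $A(u)=Mu+t$ belong to~$\cA$. The field
\[
F(x):=(\log M)\bigg(\frac{g(x_k)-g(x_k')}{g'(x_k')}\bigg)_{k=1}^m
\]
is a real linear combination of the $F_j$ with bounded coefficients. It vanishes at~$x'$, where its derivative is $\log M$. For small $r>0$, compose its time-one map with that of the constant field~$rt$. In the coordinate $u:=(x-x')/r$, the result is $A+O(r)$ on~$B_4$, uniformly in $x'$ and~$A$. Choosing first $r$ and then $\mu$ small, we can apply Corollary~\ref{C.stable} at every point $(x',y_l)$.

\smallskip\noindent{\em Step 3: conclusion.}
Fix such a $\mu$ and set
\[
\Theta:=\Theta^\mu\prod_{l,j}(y-y_l+j\mu^2)\,.
\]
This field is entire and polynomial in~$y$, and it satisfies
\begin{equation}\label{quasi}
\Theta(x+\omega,y)=e^{x\cdot\bar\omega+|\omega|^2/2}\,\Theta(x,y)\qquad(\omega\in\Lambda^m)\,.
\end{equation}
The factor in~\eqref{quasi} has modulus $e^{(|x+\omega|^2-|x|^2)/2}$, which proves~(1). By Steps 1 and~2, every point of the compact set $\Pi\times\{0\}$ is stably good for~$\Theta$. A finite cover of this set gives constants $a,b,\eta$ for which (2) holds when $x^0\in\Pi$. If $x^0\in\Pi+\omega$, we apply this case to the field $e^{-x\cdot\bar\omega-|\omega|^2/2}v(x+\omega,y)$. It defines the translated foliation, and by~\eqref{quasi} it satisfies the same bound as~$v$.
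\end{proof}

The field $\Theta$ and the constants $a,b,\eta,D$ are fixed from now on.

\section{Exposed points of invariant sets}\label{S.exposed}

Let $v$ be a bounded holomorphic field on $B_4\subset\CC^n$ with finitely many zeros, and let $Y$ be the closure in $B_4$ of a union of leaves. A point $q\in Y\cap\overline{B_1}$ is {\em $\ep$-exposed} if there is a complex linear form $\ell$ of norm~1 such that
\begin{equation}\label{exposed}
|\ell(\xi-q)-a|\geq a-\ep\qquad\text{for all }\xi\in Y\text{ with }|\xi-q|\leq1\,.
\end{equation}
This holds, for instance, if $\Real\ell(\xi-q)\leq\ep$ for all such~$\xi$.

Let $\cB(\ep)$ be the set of fields $v$ for which some such $Y$ has an $\ep$-exposed point. These sets increase with~$\ep$. Distances to $\cB(\ep)$ are taken in the supremum norm on~$B_4$. The distance to any set is a continuous function, so we will not need to know whether $\cB(\ep)$ is measurable.

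\subsection{Two deterministic lemmas}

Exposed points appear whenever an invariant set misses a large ball. Put
\[
\rho_d:=d^{1/4}\,.
\]

\begin{lemma}\label{L.ball}
There is a constant $C_0$ with the following property. Let $V\in\cH_d^*$, and let $Y\subset X$ be the closure of a nonempty union of leaves. Assume that $Y$ misses $B(p,\rho)$, where $10\leq\rho\leq\rho_d$, and let $q\in Y$ be a point nearest to~$p$. Then $V_z\in\cB(C_0/\rho)$ for every $z$ with $\dist(z,q)\leq\frac12$.
\end{lemma}

\begin{proof}
Let $p'$ be the point at distance $\rho$ from~$q$ on a minimizing geodesic from $q$ to~$p$. The function $\psi:=\dist(p',\cdot)$ satisfies $\psi\geq\psi(q)$ on~$Y$. The injectivity radius of $X$ is of order $\sqrt d$ and its curvature is $O(1/d)$. So, in the chart at~$z$, the function $\psi$ is smooth on~$B_3$, its gradient has norm $1+o(1)$, and its Hessian is $O(1/\rho)$. Write $-d\psi_q$ as a positive multiple of $\Real\ell$, with $\ell$ of norm~1. Taylor's formula gives $\Real\ell(\xi-q)\leq C_0/\rho$ for all $\xi\in Y$ with $|\xi-q|\leq1$.
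\end{proof}

Near an exposed point there are many points where the leaf is almost flat. We denote by $v^k\ell$ the result of applying the derivation $v$ to the function $\ell$ a total of $k$ times.

\begin{lemma}\label{L.flat}
Assume that~\eqref{exposed} holds with $\ep\leq a/100$, and that $\sup_{B_4}|v|\leq M$. Then for every $r\in(0,\frac12]$ there is a point $\xi_r$ with $|\xi_r-q|=r$ and
\[
|v^k\ell(\xi_r)|\leq8\ep\,k!\,(4M)^k\qquad\text{for all }k\geq1\,.
\]
\end{lemma}

\begin{proof}
Consider the function
\[
\phi(\xi):=\frac{a-\ep}{a-\ell(\xi-q)}\,.
\]
It satisfies $|\phi|\leq1$ on $Y\cap\{|\xi-q|\leq1\}$, and $\phi(q)=1-\ep/a$. We claim that there is $\xi_r\in Y$ with $|\xi_r-q|=r$ and $|\phi(\xi_r)|\geq\phi(q)$.

Suppose not. Regular points are dense in~$Y$. So there is a regular point of $Y$ near~$q$ where $|\phi|$ is larger than its supremum over $Y\cap\{|\xi-q|=r\}$. For small $\delta>0$, the function
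\[
\log|\phi(\xi)|+\delta|\xi|^2+\delta\sum_{s:\,v(s)=0}\log|\xi-s|
\]
then attains its maximum over $Y\cap\{|\xi-q|\leq r\}$ at a regular point inside the ball. The leaf through that point lies in~$Y$, and the function is strictly subharmonic on it. This contradiction proves the claim.

The integral curve $\xi(t)$ with $\xi(0)=\xi_r$ is defined for complex $|t|<1/(2M)$, and it stays in $Y\cap\{|\xi-q|\leq1\}$. Thus $\phi(\xi(t))$ takes values in the closed unit disk. For $|t|\leq1/(4M)$ the Schwarz--Pick lemma gives
\[
|\phi(\xi(t))-\phi(\xi_r)|\leq1-|\phi(\xi_r)|^2\leq2\ep/a\,.
\]
In particular $|\phi(\xi(t))|\geq\frac12$, and therefore $|\ell(\xi(t))-\ell(\xi_r)|\leq8\ep$. The lemma follows from Cauchy's estimates at $t=0$.
\end{proof}

\subsection{Exposed points are unlikely}

The next estimate tolerates a deterministic shift of moderate size. This is what will allow us to add a copy of the model to the random section.

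\begin{proposition}\label{P.unlikely}
For every positive integer $K$ there are $\beta,C>0$ and $d_0$ with the following property. Let $d\geq d_0$, $z\in X$ and $\ep\in(0,1)$, and let $h$ be a holomorphic field on $B_4$ with $\sup_{B_4}|h|\leq\ep^{-\beta}$. Then
\[
\bP\big(\dist(V_z+h,\cB(\ep))<\ep\big)\leq C\ep^K\,.
\]
\end{proposition}

\begin{proof}
We may assume that $\ep$ is small. Set
\[
N:=K+4n+1\,,\quad J:=8NK+4n\,,\quad\beta:=\frac1{16nN}\,,\quad M:=\ep^{-\beta}\,,\quad\delta:=\ep^{1/(4N)}\,.
\]
Then $M^N\leq\ep^{-1/4}$ and $M^{2n}=\delta^{-1/2}$. Write $v:=V_z+h$. By~\eqref{tail}, we have $\sup_{B_4}|v|\leq2M$ outside an event of probability $Ce^{-cM^2}\leq C\ep^K$.

Assume this bound, and assume that $v$ is within $\ep$ of a field in~$\cB(\ep)$. Apply Lemma~\ref{L.flat} to that field, and use Cauchy's estimates to return to~$v$. We obtain a point $q\in\overline{B_1}$, a form $\ell$ of norm~1, and points $\xi_r$ with $|\xi_r-q|=r$ for $0<r\leq\frac12$, such that
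\[
|v^k\ell(\xi_r)|\leq C\ep M^N\qquad(1\leq k\leq N)\,.
\]
We distinguish two cases.

\smallskip\noindent{\em Case 1: $|v(\xi_r)|\geq\delta$ for some~$r$.}
Fix in advance an $\ep$-net of the pairs $(\xi,\ell)$ with $|\xi|\leq\frac32$ and $|\ell|=1$, with at most $C\ep^{-4n}$ elements. The functions $v^k\ell(\xi)$ are $CM^N$-Lipschitz in $(\xi,\ell)$. So some pair of the net satisfies
\begin{equation}\label{jets}
|v(\xi)|\geq\delta/2\,,\qquad|v^k\ell(\xi)|\leq C\ep^{3/4}\quad(2\leq k\leq N)\,.
\end{equation}
Let us estimate the probability of~\eqref{jets} for a fixed pair, without any assumption on $\sup|v|$. For $k\geq2$,
\[
v^k\ell(\xi)=\ell\big(D^{k-1}v(\xi)[v(\xi),\dots,v(\xi)]\big)+\text{terms involving only derivatives of order at most }k-2\,.
\]
Condition on the derivatives of $v$ at~$\xi$ of order at most $k-2$. They determine $v(\xi)$ and all the $v^j\ell(\xi)$ with $j<k$. By Corollary~\ref{C.cov}(1), $v^k\ell(\xi)$ is then a complex Gaussian variable with standard deviation at least $c|v(\xi)|^{k-1}$. When $|v(\xi)|\geq\delta/2$, this is at least $c\ep^{1/4}$. The conditional probability of the $k$th inequality in~\eqref{jets} is thus at most $C(\ep^{3/4}/\ep^{1/4})^2=C\ep$. Hence~\eqref{jets} has probability at most $C\ep^{N-1}$, and Case~1 has probability at most $C\ep^{N-1-4n}=C\ep^K$.

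\smallskip\noindent{\em Case 2: $|v(\xi_r)|<\delta$ for all~$r$.}
We use only the radii $r_j:=j/(2J)$, $1\leq j\leq J$. Fix in advance a $\delta$-net of $\overline{B_1}$, with at most $C\delta^{-2n}$ points. On each sphere of radius $r_j$ about each of these points, fix a $\delta$-net with at most $C\delta^{1-2n}$ points. Moving $q$ and the $\xi_{r_j}$ to these nets, we find $J$ net points on concentric spheres of radii $r_1,\dots,r_J$ at which $|v|\leq CM\delta$. By Corollary~\ref{C.cov}(2), the values of $v$ at any such $J$ points have a bounded joint density. So Case~2 has probability at most
\[
C\delta^{-2n}\big(\delta^{1-2n}(M\delta)^{2n}\big)^J=C\delta^{J/2-2n}=C\ep^K\,.\qedhere
\]
\end{proof}

\section{Minimality and ergodicity of random foliations}\label{S.proof}

For $V\in\cH_d^*$, let $Y(V)\subset X$ be the closure of the set of regular points that are not good. It is the closure of a union of leaves, and it contains no good point. By Section~\ref{S.good}, it suffices to show that $Y(V)$ is empty with high probability.

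Fix a maximal $\frac12$-separated set $\cN\subset X$. Every point of $X$ is within distance $\frac12$ of~$\cN$. A ball of radius $r\geq1$ contains at most $Cr^{2n}$ points of~$\cN$, and $\#\cN\leq Cd^n$.

\subsection{A large ball of good points}

For $p\in X$ define the seminorm $\|V\|_p:=\sup_{B(p,2\rho_d)}|V|$ and the function
\[
\Delta_p(V):=\inf\big\{\|V-V'\|_p:\ V'\in\cH_d^*,\ Y(V')\cap B(p,\rho_d)\neq\emptyset\big\}\,,
\]
with $\inf\emptyset=\infty$. Although $\rho_d\to\infty$, the probability in the next proposition does not tend to zero.

\begin{proposition}\label{P.seed}
There is $c_0>0$ such that $\bP(\Delta_p(V)\geq1/\rho_d)\geq c_0$ for all $p\in X$ and all large~$d$.
\end{proposition}

\begin{proof}
We choose first a large number~$R$, and then take $d$ large in terms of~$R$. The constants $c,C$ do not depend on~$R$.

Let $s:=(1-R^{-2})^{1/2}$ and $T(x,y):=(sx,y)$. Consider the pulled-back vector field $h:=(\log R)\,T^*\Theta$. By Proposition~\ref{P.model}(1),
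\[
|h(x,y)|\leq C(\log R)(1+|y|)^De^{s^2|x|^2/2}\,.
\]
Since $s<1$, the field $h$ lies in the Fock space of entire maps with $\int|h|^2e^{-|\xi|^2}<\infty$. Taylor series converge in this space, and its norm controls $\sup|h|e^{-|\xi|^2/2}$. So some Taylor polynomial $P$ of~$h$ satisfies $|P-h|\leq e^{|\xi|^2/2}$ on~$\CC^n$. Let $S$ be the section that Lemma~\ref{L.peak} associates with $P$ and~$p$. For large~$d$,
\begin{equation}\label{S}
\|S\|\leq C_R\,,\qquad\sup_X|S|\leq C\log R\,,\qquad|S_p-h|\leq2e^{|\xi|^2/2}\ \text{ on }B_{3R}\,.
\end{equation}

For $z\in\cN$ put $\ep_z:=\max\{R,\dist(z,p)\}^{-1/4}$. Consider the event
\begin{equation}\label{event}
\sup_{B(p,4R)}|V|\leq(\log R)^{2/3}\,,\qquad\dist\big((V+S)_z,\cB(\ep_z)\big)\geq\ep_z\ \text{ for all }z\in\cN\,.
\end{equation}
Let $\beta$ be given by Proposition~\ref{P.unlikely} with $K=8n+4$. For large~$R$ we have $\sup_{B_4}|S_z|\leq C\log R\leq\ep_z^{-\beta}$ for all $z\in\cN$. By that proposition and~\eqref{tail}, the probability that~\eqref{event} fails is at most
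\[
CR^{2n}e^{-c(\log R)^{4/3}}+C\sum_{z\in\cN}\max\{R,\dist(z,p)\}^{-2n-1}\leq\frac CR\leq\frac12\,.
\]
We will show that~\eqref{event} implies $\Delta_p(V+S)\geq1/\rho_d$. The proposition then follows from~\eqref{shift}, with $c_0:=\frac14e^{-2C_R^2}$.

Assume~\eqref{event}. Let $V'\in\cH_d^*$ satisfy $\|V'-V-S\|_p<1/\rho_d$, and write $Y:=Y(V')$. We must prove that $Y$ misses $B(p,\rho_d)$. Since $C/\rho_d<(\rho_d+1)^{-1/4}$ for large~$d$, we have
\begin{equation}\label{notB}
V'_z\notin\cB(\ep_z)\qquad\text{for all }z\in\cN\cap B(p,\rho_d+1)\,.
\end{equation}
In the first two steps below we work in the chart at~$p$.

\smallskip\noindent{\em Step 1: $Y$ misses the slab $\{|x|\leq R,\ |y|\leq a\}$.}
On the set $\{|x|\leq2R,\ |y|\leq b\}$ we have $e^{|x|^2/2}\leq e^2e^{s^2|x|^2/2}$. There, \eqref{S} and~\eqref{event} give
\[
|V'_p-h|\leq C(\log R)^{2/3}e^{|x|^2/2}\leq\eta\,(\log R)\,e^{s^2|x|^2/2}
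\]
if $R$ is large. So the field $v:=T_*V'_p/\log R$ satisfies $|v-\Theta|\leq\eta\,e^{|x|^2/2}$ on $\{|x|\leq2sR,\ |y|\leq b\}$. By Proposition~\ref{P.model}(2), all the points of the slab are good for~$V'$.

\smallskip\noindent{\em Step 2: $Y$ misses the ball $\{|\xi|\leq2R^{1/3}\}$.}
Suppose not, and put $\lambda:=4/(aR)$. By Step~1, $|y|>a$ on the compact set $Y\cap\overline{B_R}$. Let $q=(x_q,y_q)$ maximize the function
\[
\frac1{|y|}-\lambda|\xi|
\]
on this set. The maximum is at least $\frac12R^{-1/3}-2\lambda R^{1/3}\geq\frac14R^{-1/3}$. It follows that $|q|<R/4$ and $a<|y_q|\leq4R^{1/3}$. For $\xi=(x,y)\in Y$ with $|\xi-q|\leq2$, maximality gives $1/|y|\leq1/|y_q|+2\lambda$. Hence
\[
|y|\geq|y_q|-2\lambda|y_q|^2\geq|y_q|-CR^{-1/3}\,.
\]
Let $\ell(x,y):=-y\,\overline{y_q}/|y_q|$. Then
\[
|y|=\big||y_q|-\ell(\xi-q)\big|\leq|y_q|-a+|\ell(\xi-q)-a|\,,
\]
and so $|\ell(\xi-q)-a|\geq a-CR^{-1/3}$ for all these~$\xi$.

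Take $z\in\cN$ within distance $\frac12$ of~$q$. Up to an error that tends to zero as $d\to\infty$, the charts at $p$ and~$z$ differ by an affine unitary map. Thus $q$ is $R^{-1/4}$-exposed in the chart at~$z$, if $R$ and then $d$ are large. Since $\ep_z=R^{-1/4}$, this contradicts~\eqref{notB}.

\smallskip\noindent{\em Step 3: $Y$ misses $B(p,\rho_d)$.}
Suppose not. By Step~2, the number $\rho:=\dist(p,Y)$ satisfies $R^{1/3}\leq\rho<\rho_d$. Lemma~\ref{L.ball} gives a point $z\in\cN$ with $\dist(z,p)\leq\rho+\frac12$ and $V'_z\in\cB(C_0/\rho)$. But $\max\{R,\dist(z,p)\}\leq\rho^3$, so $\ep_z\geq\rho^{-3/4}\geq C_0/\rho$ for large~$R$. This again contradicts~\eqref{notB}.
\end{proof}

\subsection{Proof of Theorem~\ref{T.X}}

We first show that, with high probability, $Y(V)$ misses some ball of radius~$\rho_d$. In~\cite{EPR} the analogous step uses an ergodic theorem. To obtain a rate we use concentration of measure instead, as in~\cite{NS09}.

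Choose points $p_1,\dots,p_I\in X$ such that the balls $B(p_i,3\rho_d)$ are disjoint and $I\geq cd^n\rho_d^{-2n}=cd^{n/2}$. Define
\[
F(V):=\sum_{i=1}^I\min\{1,\rho_d\,\Delta_{p_i}(V)\}\,.
\]
By Proposition~\ref{P.seed}, $\bE F\geq c_0I$. By~\eqref{mean} and the Cauchy--Schwarz inequality,
\[
|F(V)-F(V')|\leq\rho_d\sum_{i=1}^I\|V-V'\|_{p_i}\leq C\rho_d\sqrt I\,\|V-V'\|\,.
\]
Since $n\geq2$, the concentration inequality~\eqref{conc} yields
\begin{equation}\label{F0}
\bP(F=0)\leq2e^{-cI/\rho_d^2}\leq2e^{-c\sqrt d}\,.
\end{equation}

Now consider the open set
\[
\cU_d:=\big\{V\in\cH_d^*:\ F(V)>0\ \text{ and }\ \dist\big(V_z,\cB(C_0/\rho_d)\big)>0\text{ for all }z\in\cN\big\}\,.
\]
We may assume that $K$ is an integer. Apply Proposition~\ref{P.unlikely} with $h=0$ and with exponent $4(n+K)$. Together with~\eqref{F0}, this gives
\[
\bP(V\notin\cU_d)\leq2e^{-c\sqrt d}+Cd^n\rho_d^{-4(n+K)}\leq Cd^{-K}\,.
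\]

Let $V\in\cU_d$. Then $\Delta_{p_i}(V)>0$ for some~$i$, so $Y(V)$ misses $B(p_i,\rho_d)$. If $Y(V)$ were not empty, Lemma~\ref{L.ball} would give a point $z\in\cN$ with $V_z\in\cB(C_0/\rho_d)$, contrary to the definition of~$\cU_d$. Hence every regular point of $V$ is good, and the foliation is minimal and ergodic. This proves Theorem~\ref{T.X}, and with it Theorem~\ref{T.P}.\qed

\end{document}
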